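\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cH}{\mathcal H}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}

\begin{document}

\title{Optimal universal graphs for bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hypergraph has density at most $d$ if every vertex set $U$ spans at most $d|U|$ edges. For every $r\ge2$ and every rational $d>1/(r-1)$, we construct an $r$-uniform hypergraph with exactly $n$ vertices and $O(n^{r-1/d})$ edges that contains all $n$-vertex $r$-uniform hypergraphs of density at most $d$. This is optimal up to a constant factor, and the case $r=2$ proves a conjecture of Alon, Dodson, Jackson, McCarty, Nenadov and Southern. More generally, we determine the optimal size for families specified by a finite profile of balanced loads. For graphs we also solve the induced problem: the smallest induced-universal graph for rational density $d>1$ has $\Theta(n^d)$ vertices. Our extension to load profiles uses the layering by balanced loads in Du's work on graph matching.
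\end{abstract}

\section{Introduction and main results}

How few edges can a network have if it must contain every member of a given family of sparse networks? This question has roots in circuit design and parallel computation \cite{BCLR89}, and its induced version is equivalent to the design of short adjacency labels \cite{KNR92}. Trees, graphs of bounded degree and degenerate graphs have each been treated by their own methods. Alon, Dodson, Jackson, McCarty, Nenadov and Southern \cite{ADJ23} proposed a single parameter, the density, to govern the problem.

An \emph{$r$-graph} is a simple $r$-uniform hypergraph. It has \emph{density at most $d$} if each vertex set $U$ spans at most $d|U|$ edges. Let $\cH_r(d,n)$ be the family of $r$-graphs with at most $n$ vertices and density at most $d$. An $r$-graph is \emph{universal} for a family if it contains a copy of every member, and \emph{induced-universal} if it contains an induced copy of every member.

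It was conjectured in \cite{ADJ23} that, for every rational $d>1$, the family $\cH_2(d,n)$ has a universal graph with $O(n^{2-1/d})$ edges. The general bound obtained there is $O(n^{2-1/(\lceil d\rceil+1)})$. We prove the conjecture, for every uniformity and with no spare vertices.

\begin{theorem}\label{thm-main}
Fix an integer $r\ge2$ and a rational number $d>1/(r-1)$. The following hold for $n\ge r$, with implied constants depending only on $r$ and $d$.
\begin{itemize}
\item[(i)] There is a universal $r$-graph for $\cH_r(d,n)$ with exactly $n$ vertices and $O(n^{r-1/d})$ edges.
\item[(ii)] Every universal $r$-graph for $\cH_r(d,n)$ has $\Omega(n^{r-1/d})$ edges.
\end{itemize}
\end{theorem}

The substance is in (i); item (ii) is a counting argument of a known kind. The inequality on $d$ must be strict for graphs, since a graph containing all $n$-vertex trees needs $\Omega(n\log n)$ edges \cite{CG83}.

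Two special cases deserve mention. An $r$-graph of maximum degree $\Delta$ has density at most $\Delta/r$. So $n$ vertices and $O(n^{r-r/\Delta})$ edges suffice for maximum degree $\Delta$, whenever $\Delta\ge3$, or $\Delta=2$ and $r\ge3$. A $D$-degenerate $r$-graph has density at most $D$, so $O(n^{r-1/D})$ edges suffice for $D$-degenerate $r$-graphs with $D\ge2$. Both bounds match known lower bounds.

Density is a coarse parameter, since a small part of a graph can determine it. A finer one is the \emph{balanced load} of Hajek \cite{Haj90}, recalled in Section~\ref{subsec-load}. It assigns a number to each vertex, and its maximum is the density. Given
\[
\frac1{r-1}<d_1<\dots<d_s,\qquad n_1\ge\dots\ge n_s\ge1,
\]
let $\cH_r(\bd,\bn)$ be the family of $r$-graphs that have at most $n_1$ vertices, no vertex of load above $d_s$, and at most $n_j$ vertices of load above $d_{j-1}$ for each $2\le j\le s$. For $s=1$ this is $\cH_r(d_1,n_1)$.

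\begin{theorem}\label{thm-profile}
Fix $r\ge2$ and rational numbers $d_1,\dots,d_s$ as above. The following hold uniformly over $\bn$ with $n_1\ge r$.
\begin{itemize}
\item[(i)] The least number of edges of a universal $r$-graph for $\cH_r(\bd,\bn)$ is $\Theta\big(\sum_jn_j^{r-1/d_j}\big)$. It is attained, up to a constant factor, with $O(n_1)$ vertices.
\item[(ii)] For $r=2$, the least number of vertices of an induced-universal graph for $\cH_2(\bd,\bn)$ is $\Theta\big(\sum_jn_j^{d_j}\big)$.
\end{itemize}
\end{theorem}

Thus each range of loads is paid for separately, and joining the ranges costs only a constant factor. For example, $O(n^{3/2})$ edges suffice for graphs of density $2$, and they still suffice if $n^{3/4}$ vertices may have loads as large as $100$. With $s=1$, item (ii) says that graphs of rational density $d>1$ have adjacency labels of $d\log_2n+O(1)$ bits, which is optimal up to the additive constant.

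Our constants depend on the denominators of the densities. For irrational $d$, approximation by rationals gives the answers $n^{r-1/d+o(1)}$ and $n^{d+o(1)}$. We do not determine the lower-order factors in that case.

\subsection{Related works}

\noindent\textbf{Sparse universal graphs.} For maximum degree $\Delta\ge3$, Alon and Capalbo found universal graphs with $O(n)$ vertices and the optimal $O(n^{2-2/\Delta})$ edges \cite{AC08}. Their construction with exactly $n$ vertices loses a polylogarithmic factor \cite{AC07}. For $r$-graphs of maximum degree $\Delta$, Hetterich, Parczyk and Person \cite{HPP16} matched the lower bound $\Omega(n^{r-r/\Delta})$ when $r$ is even, $r$ divides $\Delta$, or $\Delta=2$. Nenadov \cite{Nen24} came within a polylogarithmic factor in all cases. For degenerate graphs and hypergraphs, bounds that are tight up to polylogarithmic factors were proved in \cite{ABL23,ABK25}. Theorem~\ref{thm-main} removes all of these factors.

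The closest work is \cite{ADJ23}. Besides the general bound quoted above, it reaches the exponent $2-1/d$ when the maximum degree is bounded, and the conjectured order when in addition $d$ is an integer. To our knowledge, the exponent was not previously determined for unbounded degrees, even for integer $d\ge2$.

\medskip
\noindent\textbf{Induced-universal graphs.} The optimal order is $n^k$ for arboricity $k$, by Alstrup, Dahlgaard and Knudsen \cite{ADK17}. It is $n^{\Delta/2}$ for maximum degree $\Delta$, by Butler \cite{But09} for even $\Delta$ and by Alon and Nenadov \cite{AN19} for odd $\Delta$. For $k\ge2$ and $\Delta\ge3$, these upper bounds are instances of Theorem~\ref{thm-profile}-(ii).

\medskip
\noindent\textbf{Balanced loads in graph matching.} Ding and Du \cite{DD23} showed that the density of the intersection graph decides whether two correlated Erd\H os--R\'enyi graphs can be partially matched. Du \cite{Du25} then showed that its whole load function describes which vertices can be matched. That paper does not consider universal graphs and we use none of its theorems, but it is the source of the layering by load used for Theorem~\ref{thm-profile}.

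\subsection{Intuitions and proof overview}

In the setting of \cite{Du25}, the image of a vertex carries $\log n$ units of freedom, and an edge imposes $\alpha\log n$ units of constraint. A balanced allocation shares the constraints among the vertices, and a vertex retains some freedom when its load is below $1/\alpha$. The vertices can moreover be handled in layers, from heavy to light, because an edge between layers is charged entirely to the lighter one.

Our construction admits a similar accounting. In a host of edge density $n^{-1/d}$, an edge should impose $d^{-1}\log_2n$ bits of constraint. We give every vertex an address of about $\log_2n$ bits, arranged in $a$ columns. A vertex of load at most $d$ can lend its columns to its edges so that each edge receives $a/d$ of them. To lend a column is to promise to copy it from another vertex of the edge. The host consists of all $r$-sets of addresses with that many coincidences. Heavier layers have fewer vertices, so their addresses are shorter and are completed first.

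The difficulty is that copying makes addresses collide. In each column the promises form a digraph of out-degree at most one, and a whole component of it would have to receive the same bits. To cut these components we assign \emph{levels}: a vertex of level $h$ has the last $h$ bits of every column deleted. Such a vertex needs a larger neighborhood in the host, so high levels must be rare. On the other hand, the remaining components must be small compared with the cells into which the addresses divide the vertices.

Both requirements can be met. Because $d>1/(r-1)$, each vertex of an edge can be spared from being copied in at least one column. A vertex of level $h$ then costs a factor $2^{(a-1)h}$, while the corresponding cells have size about $2^{ah}$. We choose the levels by minimizing a potential that exploits this gap. We then choose the bits by the Beck--Fiala theorem. The errors at all scales are summable, so no logarithm is lost.

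Several ingredients are borrowed. Covering the edges by subgraphs with a simple structure and embedding in a product is the strategy of \cite{AC07,AC08}. Covers by graphs with unicyclic components, and their hypergraph analogues, were used in \cite{ADJ23,Nen24}. Discrepancy rounding and the counting of lifts also appear in \cite{ADJ23}. Storing separators high in a tree of cells goes back to \cite{CG83,BCLR89}, and reducing the number of host vertices with expanders is in the spirit of \cite{AC07}. The main new step is Proposition~\ref{prop-address}, which builds one hierarchy for all columns and all layers, with no assumption on the degrees.

Section~\ref{sec-prelim} collects the tools. Section~\ref{sec-positive} proves the upper bounds and Section~\ref{sec-negative} the lower bounds. Two standard lemmas are proved in the appendix.

\subsection{Notations}

\begin{itemize}
\item We write $[m]=\{1,\dots,m\}$ and $x_+=\max\{x,0\}$.
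\item An arc $u\to v$ has \emph{tail} $u$ and \emph{head} $v$. Components of a digraph are those of its underlying undirected graph. A directed path may have no arcs.
\item Implied constants depend only on $r$ and $d_1,\dots,d_s$, unless stated otherwise.
\item We fix a positive integer $q$ such that $q_j=q/d_j$ is an integer for every $j$. Note that $q_j<(r-1)q$.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{Balanced load}\label{subsec-load}

An \emph{allocation} on an $r$-graph $H=(V,E)$ is a family of numbers $\theta(e,v)\ge0$, for $v\in e\in E$, with $\sum_{v\in e}\theta(e,v)=1$ for every edge $e$. The load of $v$ is $\partial\theta(v)=\sum_{e\ni v}\theta(e,v)$. The allocation is \emph{balanced} if $\theta(e,v)>0$ only when $v$ has the smallest load in $e$. Balanced allocations exist, and they all have the same load function \cite{Haj90}. This function is the balanced load, which is what we mean by ``load'' when no allocation is specified.

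\begin{lemma}\label{lem-density}
The following are equivalent: $H$ has density at most $d$; some allocation has all loads at most $d$; all balanced loads are at most $d$.
\end{lemma}

\begin{proof}
Under any allocation, a set $U$ spans at most $\sum_{v\in U}\partial\theta(v)$ edges. So the third statement implies the second, and the second implies the first. Now let $\theta$ be balanced and let $U$ be the set of vertices of maximum load. An edge that gives positive mass to $U$ lies inside $U$. Hence $U$ spans exactly $|U|\max\partial\theta$ edges, and the first statement implies the third.
\end{proof}

For $H\in\cH_r(\bd,\bn)$ with a balanced allocation $\theta$, define the \emph{layers}
\[
V_1=\{v:\partial\theta(v)\le d_1\},\qquad V_j=\{v:d_{j-1}<\partial\theta(v)\le d_j\}\quad(2\le j\le s).
\]
Let $E_j$ be the set of edges that meet $V_j$ and no layer of smaller index. By the balance condition, an edge of $E_j$ gives all of its mass to $V_j$. In particular,
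\begin{equation}\label{eq-layer-size}
|V_j|\le n_j,\qquad |E_j|\le d_jn_j.
\end{equation}

\subsection{The slot decomposition}

The next lemma is a discrete form of the allocation. Each vertex has $q$ slots, and $v\in O_i(e)$ means that $v$ gives its $i$-th slot to $e$.

\begin{lemma}\label{lem-slots}
Let $H\in\cH_r(\bd,\bn)$. There are sets $O_i(e)$, for $i\in[q]$ and $e\in E$, such that:
\begin{itemize}
\item[(i)] if $e\in E_j$, then $O_i(e)\subset e\cap V_j$, $|O_i(e)|\le r-1$ and $\sum_i|O_i(e)|=q_j$;
\item[(ii)] for each $i$, the sets $O_i(e)$, $e\in E$, are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Consider nonnegative variables $y(e,v)$, for $e\in E_j$ and $v\in e\cap V_j$, subject to
\[
\sum_vy(e,v)=q_j,\qquad\sum_ey(e,v)\le q.
\]
The values $q_j\theta(e,v)$ satisfy these constraints, since $q_jd_j=q$. By the integrality of network flows there is an integer solution $y$.

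Form a bipartite multigraph with $y(e,v)$ links between $e$ and $v$. As $q_j<(r-1)q$, we can split each node $e$ into $r-1$ nodes of degree at most $q$. By K\H onig's theorem, the links now have a proper coloring with $q$ colors. Let $O_i(e)$ be the set of vertices linked in color $i$ to one of the pieces of $e$. Each color occurs at most once at each vertex and at most once at each piece, which gives both claims.
\end{proof}

\subsection{Discrepancy and expansion}

We need the vector form of the Beck--Fiala theorem \cite{BF81} and a consequence of the existence of expanders. Proofs are in the appendix.

\begin{lemma}\label{lem-BF}
If $v_1,\dots,v_N$ are real vectors with $\|v_k\|_1\le t$ for all $k$, then there are signs $\sigma_k\in\{-1,1\}$ with $\|\sum_k\sigma_kv_k\|_\infty\le2t$.
\end{lemma}

\begin{lemma}\label{lem-transport}
For every $L$ there is $L'$ with the following property. For each $g\ge1$ there is a symmetric relation $\sim$ on $[g]$, with every element related to at most $L'$ elements, such that the following holds. Suppose $S=S_1\sqcup\dots\sqcup S_g$ and $T=T_1\sqcup\dots\sqcup T_g$ have equal size, and all parts have size between $1$ and $L$. Then some bijection from $S$ to $T$ maps each $S_p$ into $\bigcup_{p'\sim p}T_{p'}$.
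\end{lemma}

\section{Proof of the positive results}\label{sec-positive}

All three constructions use the same system of addresses. Fix integers $a\ge1$ and $0=k_1\le\dots\le k_s\le K$, and put
\[
K_j=K-k_j,\qquad\delta(h)=\min_j|h-k_j|.
\]
Given a constant $C_0\ge1$, a \emph{name} is a triple $z=(\ell,x,y)$ consisting of
\begin{itemize}
\item a \emph{level} $\ell\in\{0,\dots,K\}$;
\item bits $x_{h,i}\in\{0,1\}$, one for each \emph{height} $\ell<h\le K$ and each \emph{column} $i\in[a]$;
\item an integer \emph{index} $1\le y\le C_02^{\delta(\ell)/2}$.
\end{itemize}
Let $\mathcal N$ be the set of names. For $\ell\ge k_j$ we have $\delta(\ell)\le\ell-k_j$, and so
\begin{equation}\label{eq-names}
\#\{\text{names of level }\ell\}\le C_0\,2^{aK_j}\,2^{-(a-1/2)(\ell-k_j)}.
\end{equation}
We write $z\to_iz'$ if
\[
\ell(z)\le\ell(z')+1\qquad\text{and}\qquad x_{h,i}(z)=x_{h,i}(z')\ \text{ for all }\ \ell(z')+1<h\le K.
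\]

\begin{proposition}\label{prop-address}
There are constants $C_0,C_1$, depending only on $a$ and $s$, such that the following holds. Let $X=X_1\sqcup\dots\sqcup X_s$ with $|X_j|\le2^{aK_j}$. Let $D_1,\dots,D_a$ be loopless digraphs on $X$, each with out-degrees at most one and with no arc from $X_j$ to $X_{j'}$ when $j'<j$. Then there is an injection $\psi:X\to\mathcal N$ with these properties.
\begin{itemize}
\item[(i)] If $v\in X_j$, then $\psi(v)$ has level at least $k_j$.
\item[(ii)] If $u\to v$ is an arc of $D_i$, then $\psi(u)\to_i\psi(v)$.
\item[(iii)] Suppose $s=1$ and $0\le h\le K$. For any prescribed bits at the heights above $h$, at least $\big(|X|2^{-aK}-C_12^{-h/4}\big)2^{ah}$ names in $\psi(X)$ have level at most $h$ and carry these bits.
\end{itemize}
\end{proposition}

We first derive the upper bounds from this proposition, and then prove it in Sections~\ref{subsec-levels} and~\ref{subsec-bits}. In each application $a$ is a constant, and $K_j$ is the least integer with $2^{aK_j}\ge(1+d_s)n_j$. We take $K=K_1$ and $k_j=K-K_j$. Then $2^{aK_j}=\Theta(n_j)$, and $|\mathcal N|=O(n_1)$ by \eqref{eq-names}.

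\subsection{The universal hypergraph}\label{subsec-host}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm-profile}-(i), assuming Proposition~\ref{prop-address}]
Take $a=rq$ and $b_j=rq_j=a/d_j$. A \emph{$j$-pattern} on an $r$-set is a sequence $(T_1,\dots,T_a)$ of directed paths within that set, with $b_j$ arcs in total, such that each element is the head of at most $a-1$ arcs in total.

The host $\Gamma$ has vertex set $\mathcal N$. An $r$-set of names is an edge if, for some $j$, all its members have level at least $k_j$, and it has a $j$-pattern such that $z\to_iz'$ for every $i$ and every arc $z\to z'$ of $T_i$.

\smallskip
\emph{Counting the edges.} Fix $j$, one of the $O(1)$ $j$-patterns on $[r]$, and levels $\ell_1,\dots,\ell_r\ge k_j$. Let $g_t\le a-1$ be the number of arcs with head $t$, so that $\sum_tg_t=b_j$. Choose names $z_1,\dots,z_r$ of these levels, independently and uniformly. Their bits are then independent and uniform.

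We may assume that the levels obey the inequalities required by the pattern. An arc with head $t$ then requires at least $K-\ell_t-1$ equalities between bits. For each height and column, the required equalities lie along a path, so all of the equalities are independent. Their number is at least
\[
\sum_tg_t(K-\ell_t-1)=b_j(K_j-1)-\sum_tg_t(\ell_t-k_j).
\]
By \eqref{eq-names}, the number of tuples that satisfy them is
\[
O\Big(2^{raK_j-b_jK_j}\prod_{t=1}^r2^{-(a-1/2-g_t)(\ell_t-k_j)}\Big)
=O\Big(n_j^{r-1/d_j}\prod_{t=1}^r2^{-(\ell_t-k_j)/2}\Big).
\]
The sum over the levels converges. Hence $\Gamma$ has $O(\sum_jn_j^{r-1/d_j})$ edges.

\smallskip
\emph{Embedding.} Let $H\in\cH_r(\bd,\bn)$ and apply Lemma~\ref{lem-slots}. Identify the columns with the pairs $(i,t)\in[q]\times[r]$. For an edge $e\in E_j$, form a directed path $T_{i,t}(e)$ by listing $O_i(e)$ in some order and appending one vertex of $e\setminus O_i(e)$. The tails of this path are exactly $O_i(e)$, so the paths of $e$ have $rq_j=b_j$ arcs in total.

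Since $q_j<(r-1)q$, there is an $i^*$ with $|O_{i^*}(e)|\le r-2$. We choose $T_{i^*,t}(e)$ so that the $t$-th vertex of $e$ is not a head. If that vertex lies in $O_{i^*}(e)$, we list it first. Otherwise we append a different vertex, which is possible because at least two vertices of $e$ lie outside $O_{i^*}(e)$. A vertex is the head of at most one arc of each path, so the paths of $e$ now form a $j$-pattern.

Let $D_{i,t}=\bigcup_eT_{i,t}(e)$. Its out-degrees are at most one by Lemma~\ref{lem-slots}-(ii). An arc coming from $E_j$ has its tail in $V_j$ and its head in $V_j\cup\dots\cup V_s$. So Proposition~\ref{prop-address} applies with $X_j=V_j$. By its items (i) and (ii), the injection $\psi$ maps every edge of $H$ to an edge of $\Gamma$.
\end{proof}

\subsection{Reduction to exactly $n$ vertices}

\begin{proof}[Proof of Theorem~\ref{thm-main}-(i), assuming Proposition~\ref{prop-address}]
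Use the construction above with $s=1$, $d_1=d$ and $n_1=n$. By adding isolated vertices, we may assume that the hypergraph $H$ to be embedded has exactly $n$ vertices. The ratio $n2^{-aK}$ is bounded below by a positive constant. So we can fix a constant $h_0$ for which the bound in Proposition~\ref{prop-address}-(iii) is positive at $h=h_0$. If $K<h_0$, then $n$ is bounded and we use the complete $r$-graph.

Otherwise, let $g=2^{a(K-h_0)}=\Theta(n)$. Divide the names of level at most $h_0$ into $g$ groups according to their bits at the heights above $h_0$. Distribute the other $O(n)$ names as evenly as possible among these groups. The groups have bounded size and do not depend on $H$. Each of them meets $\psi(V)$, and in particular $g\le n$.

Divide $[n]$ into $g$ nonempty groups of bounded size. Let $L$ be a constant bounding the sizes of the groups of both kinds, and take the relation of Lemma~\ref{lem-transport}. Say that a name in group $p$ is \emph{linked} to the elements of $[n]$ in the groups $p'\sim p$. Define $\Gamma^*$ on $[n]$ by declaring an $r$-set $\{w_1,\dots,w_r\}$ to be an edge if $\Gamma$ has an edge $\{z_1,\dots,z_r\}$ with $z_t$ linked to $w_t$ for all $t$. Each name has $O(1)$ links, so $\Gamma^*$ has $O(n^{r-1/d})$ edges.

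By Lemma~\ref{lem-transport}, there is a bijection from $\psi(V)$ to $[n]$ along links. Its composition with $\psi$ embeds $H$ in $\Gamma^*$.
\end{proof}

\subsection{The induced-universal graph}

Now let $r=2$. We give names to the edges as well as to the vertices. When both ends of an edge pay for it, each of them records the name of that edge, so that non-edges cannot be mistaken for edges.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm-profile}-(ii), assuming Proposition~\ref{prop-address}]
Let $R=\prod_jq_j$, $a=Rq$ and $b_j=Rq_j=a/d_j$. Note that $b_j<a$. For $c\in[a]$, call a name $z'$ \emph{$c$-near} to $z$ if $\ell(z)\le\ell(z')+2$ and, in at least $a-c$ columns, the two names have the same bits at all heights above $\ell(z')+2$. For a given $z$, the number of $c$-near names of level at least $k_j$ is
\begin{equation}\label{eq-near}
O\Big(\sum_{\ell\ge k_j}2^{c(K-\ell)}\,2^{(\ell-k_j)/2}\Big)=O(2^{cK_j}).
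\end{equation}

\emph{The host.} A \emph{$j$-label} is a triple $(z,A,B)$, where $z$ is a name and $A,B$ are disjoint sets of names, subject to three conditions:
\begin{itemize}
\item all of these names have level at least $k_j$;
\item $|A|+|B|\le q$;
\item each $z'\in A\cup B$ is $c(z')$-near to $z$, for some integers $c(z')\in[a]$ with $\sum_{z'}c(z')\le a(d_j-1)$.
\end{itemize}
By \eqref{eq-names} and \eqref{eq-near}, the number of $j$-labels is
\[
O\big(2^{aK_j}\,2^{a(d_j-1)K_j}\big)=O(n_j^{d_j}).
\]
The vertices of the host are the $j$-labels for all $j$. Distinct labels $(z,A,B)$ and $(z',A',B')$ are adjacent if $A\cap A'\ne\emptyset$, or $z\in B'$, or $z'\in B$.

\smallskip
\emph{The digraphs.} Let $H\in\cH_2(\bd,\bn)$ and apply Lemma~\ref{lem-slots}. For $u\in e\in E_j$, let $y(e,u)$ be the number of $i\in[q]$ with $u\in O_i(e)$. Say that $u$ \emph{owns} $e$ if $y(e,u)>0$. Put
\[
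c(e,u)=(a-b_j)\,y(e,u)/q_j.
\]
This is an integer, and it is positive exactly when $u$ owns $e$. Owners of edges of $E_j$ lie in $V_j$, and $\sum_ey(e,u)\le q$. Therefore
\begin{equation}\label{eq-budget}
c(e,u)+c(e,v)=a-b_j\quad(e=uv\in E_j),\qquad\sum_{e\ni u}c(e,u)\le(a-b_j)d_j=a(d_j-1)\quad(u\in V_j).
\end{equation}

Let $X_j=V_j\cup E_j$, which has at most $2^{aK_j}$ elements by \eqref{eq-layer-size}. Identify the columns with $[q]\times[R]$, and consider an edge $e=uv\in E_j$. If $O_i(e)=\{u\}$, put the arcs $u\to e$ and $e\to v$ in each of the columns $(i,t)$. Do the same with $u$ and $v$ interchanged. This uses $b_j$ columns. Among the other $a-b_j$ columns, put the arc $e\to v$ in $c(e,u)$ of them and the arc $e\to u$ in the remaining $c(e,v)$.

Every element has out-degree at most one in each column, and no arc decreases the layer index. Let $\psi$ be given by Proposition~\ref{prop-address}.

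\smallskip
\emph{The embedding.} Suppose that $u$ owns $e=uv\in E_j$. There are two cases.
\begin{itemize}
\item If $v$ also owns $e$, then $u$ and $e$ are joined by an arc in $a-c(e,u)$ columns. One of these arcs is $u\to e$, so $\ell(\psi(u))\le\ell(\psi(e))+1$. Whichever way an arc points, it forces agreement in its column at all heights above $\ell(\psi(e))+2$. Thus $\psi(e)$ is $c(e,u)$-near to $\psi(u)$. We put $\psi(e)$ in a set $A_u$.
\item If $v$ does not own $e$, then $c(e,u)=a-b_j$, and the path $u\to e\to v$ is present in $b_j$ columns. Thus $\psi(v)$ is $c(e,u)$-near to $\psi(u)$. We put $\psi(v)$ in a set $B_u$.
\end{itemize}
A vertex owns at most $q$ edges. By \eqref{eq-budget} and Proposition~\ref{prop-address}-(i), the triple $(\psi(u),A_u,B_u)$ is a $j$-label for every $u\in V_j$.

Since $\psi$ is injective, distinct vertices $u,v$ receive distinct labels. Moreover, $A_u\cap A_v\ne\emptyset$ if and only if $uv$ is an edge with two owners, and $\psi(v)\in B_u$ if and only if $uv$ is an edge owned by $u$ alone. Every edge has an owner, so these labels induce a copy of $H$.
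\end{proof}

\subsection{The choice of levels}\label{subsec-levels}

It remains to prove Proposition~\ref{prop-address}. From here to the end of the section, constants depend only on $a$ and $s$. For $0\le h\le K$, set
\[
\varepsilon_h=2^{-\delta(h)/4},\qquad w(h)=\varepsilon_h^2\,2^{ah},\qquad\tau_h=9\beta\,\varepsilon_h2^{ah},\qquad\text{where }\beta=1+12as.
\]
We will use the following facts, which are immediate from the definitions:
\begin{equation}\label{eq-weights}
\sum_h\varepsilon_h\le12s,\qquad w(k_j)=2^{ak_j},\qquad w(h)\ge2^{a-1/2}w(h-1).
\end{equation}
In particular $w$ is increasing and $w\ge w(0)=1$.

Call a function $\ell:X\to\{0,\dots,K\}$ \emph{admissible} if $\ell\ge k_j$ on $X_j$ for every $j$, and $\ell(u)\le\ell(v)+1$ for every arc $u\to v$ of $D_1\cup\dots\cup D_a$. The \emph{weight} of a set $Y\subset X$ is
\[
w_\ell(Y)=\sum_{v\in Y}w(\ell(v)).
\]
For $1\le h\le K$ and $i\in[a]$, an \emph{$(h,i)$-cluster} is a component of the subgraph of $D_i$ induced by $\{v:\ell(v)<h\}$.

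\begin{lemma}\label{lem-levels}
There is an admissible $\ell$ such that $w_\ell(X)\le\beta s2^{aK}$ and every $(h,i)$-cluster has weight at most $2\tau_h$.
\end{lemma}

\begin{proof}
Let $\ell$ be an admissible function that minimizes
\[
\Phi(\ell)=w_\ell(X)+\sum_{h=1}^K\sum_{i=1}^a\varepsilon_h\,P_{h,i}(\ell),\qquad P_{h,i}(\ell)=\sum_{(h,i)\text{-clusters }Y}\big(w_\ell(Y)-\tau_h\big)_+.
\]
The function $\ell_0$ that equals $k_j$ on $X_j$ is admissible, because no arc decreases the layer index. Its total weight is at most $s2^{aK}$. Hence
\[
w_\ell(X)\le\Phi(\ell)\le\Phi(\ell_0)\le\beta\,w_{\ell_0}(X)\le\beta s2^{aK}.
\]

Suppose that some $(h,i)$-cluster $Y$ has weight greater than $2\tau_h$. It is connected and has out-degrees at most one, so it contains at most one cycle. There is therefore a set $Z\subset Y$ of at most two vertices such that every component of $Y-Z$ has weight at most $w_\ell(Y)/2$. To find $Z$, delete a vertex of the cycle if there is one, and then a weighted centroid of the heaviest remaining tree. Define
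\[
\ell'(v)=\max\{\ell(v),\ h-\operatorname{dist}(Z,v)\},
\]
where $\operatorname{dist}(Z,v)$ is the directed distance from $Z$ to $v$ in $D_1\cup\dots\cup D_a$. Then $\ell'$ is admissible and equals $h$ on $Z$.

At most $2a^t$ elements lie at distance $t$ from $Z$. Using \eqref{eq-weights} and $a\le2^{a-1}$, we get
\begin{equation}\label{eq-cascade}
w_{\ell'}(X)-w_\ell(X)\le\sum_{t=0}^h2a^tw(h-t)\le2w(h)\sum_{t\ge0}2^{-t/2}\le8w(h).
\end{equation}

We compare the penalties of $\ell$ and $\ell'$ in two steps. First, replace the clusters of $\ell$ by those of $\ell'$, keeping the old weights. This only deletes elements and splits clusters. The function $x\mapsto(x-\tau)_+$ is increasing and superadditive on $[0,\infty)$, so no penalty $P_{h',i'}$ increases.

Moreover, $Y$ is replaced by pieces of weight at most $w_\ell(Y)/2$. Their total penalty is at most $w_\ell(Y)-2\tau_h$. This is clear if no piece, or at least two pieces, have weight above $\tau_h$. If exactly one does, the penalty is at most $w_\ell(Y)/2-\tau_h\le w_\ell(Y)-2\tau_h$. So $P_{h,i}$ falls by at least $\tau_h$.

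Second, replace the old weights by the new ones. By \eqref{eq-cascade}, this raises the total weight and each $P_{h',i'}$ by at most $8w(h)$. Altogether,
\[
\Phi(\ell')-\Phi(\ell)\le8w(h)(1+12as)-\varepsilon_h\tau_h=8\beta w(h)-9\beta w(h)<0.
\]
This contradicts the choice of $\ell$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-address}}\label{subsec-bits}

\begin{proof}[Proof of Proposition~\ref{prop-address}]
Fix the levels given by Lemma~\ref{lem-levels}. We choose the bits for $h=K,K-1,\dots,1$ in turn and, at each height, for $i=1,\dots,a$ in turn. At step $(h,i)$ the elements of level less than $h$ receive the bit $x_{h,i}$, and this bit is constant on each $(h,i)$-cluster.

Any such choice gives (i) and (ii). Item (i) is part of admissibility. If $u\to v$ is an arc of $D_i$, then $\ell(u)\le\ell(v)+1$. For $h>\ell(v)+1$, both ends have level less than $h$, so they lie in the same $(h,i)$-cluster. This gives (ii).

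\smallskip
\emph{One step.} Just before step $(h,i)$, the elements of level less than $h$ are divided into \emph{cells} according to all the bits they have received. We allow empty cells. To each $(h,i)$-cluster $Y$, attach the vector that has two coordinates for every cell $Q$, namely $w_\ell(Y\cap Q)$ and $|Y\cap Q|$. Its $\ell_1$-norm is at most $2w_\ell(Y)\le4\tau_h$.

Apply Lemma~\ref{lem-BF} to these vectors, and use the signs as bits. Each cell splits into two parts. The weight of each part is within $4\tau_h$ of half the weight of the cell, and the same holds for cardinalities. After the $a$ steps at height $h$, each cell has been split into $2^a$ parts. Each part has a $2^{-a}$ fraction of the weight and of the cardinality of that cell, up to an additive error of at most $4\tau_h(1+\frac12+\frac14+\cdots)=8\tau_h$.

\smallskip
\emph{Injectivity.} An \emph{$h$-block} is the set of elements of level at most $h$ with prescribed bits at the heights above $h$. When we begin height $h$, the cells are the $h$-blocks with their elements of level $h$ removed. When we finish it, the cells are the $(h-1)$-blocks. Let $M_h$ be the largest weight of an $h$-block. Then
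\[
M_K\le\beta s2^{aK},\qquad M_{h-1}\le2^{-a}M_h+8\tau_h.
\]
Dividing by $2^{a(h-1)}$ and summing over the heights, we obtain
\[
\frac{M_h}{2^{ah}}\le\beta s+72\beta\,2^a\sum_{h'>h}\varepsilon_{h'}\le\beta s\,(1+864\cdot2^a)=:C_0.
\]
So an $h$-block contains at most $M_h/w(h)\le C_02^{\delta(h)/2}$ elements of level exactly $h$. We give them distinct indices $y$. This defines an injection $\psi:X\to\mathcal N$.

\smallskip
\emph{Occupancy.} Suppose $s=1$, so that $\delta(h)=h$. Let $m_h$ be the smallest cardinality of an $h$-block. Then $m_K=|X|$ and
\[
m_{h-1}\ge2^{-a}\big(m_h-C_02^{h/2}\big)-8\tau_h.
\]
Consequently,
\[
\frac{m_{h-1}}{2^{a(h-1)}}\ge\frac{m_h}{2^{ah}}-\big(C_0+72\beta\,2^a\big)2^{-h/4}.
\]
Summing this geometric series gives (iii).
\end{proof}

\section{Proof of the negative results}\label{sec-negative}

The lower bounds come from a large supply of hypergraphs in which all loads are equal.

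\begin{proposition}\label{prop-many}
Fix $r\ge2$ and a rational $d>1/(r-1)$. There is $c>0$ such that, for every large $n$, the following holds for some $\nu\in[n/2,n]$. There are at least $(cn)^{(r-1)d\nu}$ distinct $r$-graphs on $[\nu]$ with density at most $d$, exactly $d\nu$ edges and no isolated vertices.
\end{proposition}

\begin{proof}
Choose an integer $L>r$ such that $dL$ is an integer. We first define a multi-hypergraph $F_0$ on $\{0,\dots,L-1\}$. For $0\le t<dL$, the edge $e_t$ consists of the $r$ consecutive residues modulo $L$ starting at $\lfloor t/d\rfloor$. Put
\[
\theta(e_t,v)=d\cdot\operatorname{length}\big([t/d,(t+1)/d)\cap[v,v+1)\big).
\]
Since $1/d<r-1$, this is supported on $e_t$. It is an allocation in which every vertex has load $d$.

An \emph{$N$-lift} replaces each vertex $v$ by the fiber $\{v\}\times\mathbb Z_N$, and each edge by $N$ disjoint transversals of its fibers. An allocation pulls back to any lift and has the same loads there. The hypergraph $F_0$ has a simple lift $F$. To obtain one, take $N=dL$ and lift $e_t=(v_1,\dots,v_r)$ to the sets
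\[
\{(v_1,y),(v_2,y+t),(v_3,y),\dots,(v_r,y)\},\qquad y\in\mathbb Z_N.
\]
Parallel edges have the same starting vertex and different values of $t$, so their lifts are distinct.

Let $f$ be the number of vertices of $F$, so that $F$ has $df$ edges. Put $N=\lfloor n/f\rfloor$ and $\nu=Nf$. The $N$-lifts of $F$ are simple, have $d\nu$ edges and have no isolated vertices. They have density at most $d$ by Lemma~\ref{lem-density}. Their number is
\[
(N!)^{(r-1)df}\ge(N/\mathrm e)^{(r-1)d\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}-(ii) and of the lower bounds in Theorem~\ref{thm-profile}]
Let $n$ be large, and let $\Gamma$ be universal for $\cH_r(d,n)$, with $M$ edges. Each hypergraph in Proposition~\ref{prop-many} arises by choosing $d\nu$ edges of $\Gamma$ and labeling the $\nu$ vertices that they cover. Therefore
\[
(cn)^{(r-1)d\nu}\le\nu!\binom{M}{d\nu}\le\nu^\nu\Big(\frac{\mathrm eM}{d\nu}\Big)^{d\nu},
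\]
which gives $M=\Omega(n^{r-1/d})$.

If instead $r=2$ and $\Gamma$ is induced-universal, with $M$ vertices, then each of these graphs is determined by a map from $[\nu]$ to $V(\Gamma)$. So $M^\nu\ge(cn)^{d\nu}$, and $M=\Omega(n^d)$.

Finally, $\cH_r(\bd,\bn)$ contains $\cH_r(d_j,n_j)$ for every $j$, by Lemma~\ref{lem-density}. We apply the two bounds to the largest term of the relevant sum. If the corresponding $n_j$ is bounded, the claim is trivial, because the family contains the hypergraph with a single edge.
\end{proof}

\appendix
\section{Deferred proofs in Section~\ref{sec-prelim}}

\begin{proof}[Proof of Lemma~\ref{lem-BF}]
We may assume $t>0$. Start from $\sigma=0\in[-1,1]^N$, and call $k$ floating if $|\sigma_k|<1$. Call a coordinate $p$ large if $\sum_{k\text{ floating}}|v_k(p)|>t$. As long as some index is floating, there are fewer large coordinates than floating indices. So we can move the floating entries of $\sigma$ along a line that preserves $\sum_k\sigma_kv_k(p)$ for every large $p$, until another entry reaches $\pm1$.

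Repeat until no index is floating. The sum in a coordinate remains zero while that coordinate is large. Afterwards it changes by at most $2t$ in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-transport}]
There is an absolute constant $\gamma>0$ such that, for every $g$, some graph on $[g]$ with absolutely bounded degrees has the following property: each set $P$ with $|P|\le g/2$ has at least $(1+\gamma)|P|$ vertices within distance one of it (see, e.g., \cite{HLW06}). Choose an integer $t$ with $(1+\gamma)^t\ge L$. The $t$-neighborhood of any set $P$ then has more than $g/2$ elements or at least $L|P|$ elements. Let $p\sim p'$ mean that the distance between $p$ and $p'$ is at most $2t$.

If the required bijection does not exist, Hall's theorem gives sets $S'\subset S$ and $T'\subset T$ with $|S'|+|T'|>|S|$, such that no part meeting $S'$ is related to a part meeting $T'$. Let $P$ and $P'$ be the index sets of these parts. Their $t$-neighborhoods are disjoint. By symmetry, we may assume that the $t$-neighborhood of $P$ has at most $g/2$ elements, and hence at least $L|P|$.

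The parts of $T$ indexed by this neighborhood avoid $T'$, and they contain at least $L|P|\ge|S'|$ elements. Thus $|S'|+|T'|\le|T|=|S|$, a contradiction.
\end{proof}

\end{document}
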